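\documentclass[11pt,reqno,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Inverse scattering on surfaces of arbitrary topology]{Inverse scattering
with exponentially decaying coefficients on arbitrary surfaces with Euclidean ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

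\begin{document}

\begin{abstract}
The scattering matrix at one nonzero frequency is shown to determine a surface
with Euclidean ends, together with a unitary connection and a potential on it, up
to conformal and gauge equivalence. The genus and the number of ends are
arbitrary, and the coefficients may decay at any exponential rate. In particular,
fixed energy uniqueness holds for exponentially decaying real potentials in the
plane, with no smallness assumption.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we recover the operator
\[ L_{X,V}=(d+iX)^*(d+iX)+V, \]
and the surface on which it acts, from its scattering matrix $S(\la)$ at a single
frequency. The surface has Euclidean ends and any topology, and the coefficients
decay exponentially.

In $\R^d$ with $d\geq3$, exponential decay is known to suffice for uniqueness; see
\cite{N2,UV} and, for magnetic potentials, \cite{ER,PSU}. In the plane, two
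exponentially decaying potentials with the same scattering matrix agree provided
that one of them is small relative to the energy \cite{N1}, \cite[Theorem 3]{GN},
while uniqueness fails in the Schwartz class \cite{GN}. For compactly supported
coefficients the question reduces to a Calder\'on problem. This was solved in
\cite{B} for potentials in the plane, and on surfaces in \cite{GT,GT2,AGTU} for
potentials, connections and systems. An unknown compact surface and a smooth
potential were recovered together in \cite{CLT}.

The closest results concern a known surface of genus $\mathcal G$ with $N$
Euclidean ends. Guillarmou, Salo and Tzou \cite{GST} recover $V\in C^{1,\beta}$,
when $X=0$, in two cases: if $N\geq\max(2\mathcal G+1,2)$ and $V$ decays faster
than every exponential, or if $N\geq\mathcal G+1$ and $V$ decays faster than every
Gaussian. Pohjola and Tzou \cite{PT} extend the first case to scalar magnetic
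potentials of class $H^{3+\eps_0}$ which decay faster than every exponential. We
remove the topological condition, replace super-exponential decay by exponential
decay, lower the regularity, allow bundles of any rank, and do not assume that the
surface is known.

By a surface with $N\geq1$ Euclidean ends we mean a connected oriented smooth
Riemannian surface $(M,g)$ without boundary in which the complement of a compact
set is a disjoint union $E_1\cup\dots\cup E_N$, each $E_k$ being equipped with an
orientation preserving isometry $z:E_k\to\{|z|>1\}\subset\C$. These coordinates
identify the ends of any two such surfaces. Let $r\geq1$ be a smooth function
equal to $|z|$ where $|z|\geq2$, and less than $2$ elsewhere. Functions take
values in $\C^n$. The $1$-form $X$ and the function $V$ take values in the
Hermitian $n\times n$ matrices, and satisfy
\begin{equation}\label{decay}
X,\ d^*X,\ V\in e^{-\gamma r}L^\infty(M)\qquad\text{for some }\gamma>0 .
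\end{equation}

\begin{theorem}\label{main}
For $j=1,2$ let $(M_j,g_j)$ be a surface with $N\geq1$ Euclidean ends, and let
$X_j,V_j$ satisfy \eqref{decay}. Suppose that the scattering matrices satisfy
$S_1(\la)=S_2(\la)$ for one $\la\in\R\setminus\{0\}$. Then there is a
diffeomorphism $\kappa:M_1\to M_2$, equal to the identity on the ends, with
$\kappa^*g_2=\sigma g_1$ for a positive function $\sigma$, and there is a unitary
matrix function $\Theta\in I+e^{-\gamma r}W^{1,\infty}(M_1)$ such that
\[
\kappa^*X_2=\Theta X_1\Theta^{-1}+i\,d\Theta\,\Theta^{-1},\qquad
\sigma\,(\kappa^*V_2-\la^2)=\Theta(V_1-\la^2)\Theta^{-1}.
\]
\end{theorem}

These transformations preserve $S(\la)$, so nothing more can be recovered. By the
examples of \cite{GN}, condition \eqref{decay} cannot be weakened to decay faster
than all powers of $r$. If $V_1=V_2=0$, then $\kappa$ is an isometry. If the two
surfaces are the same, then $\kappa$ is the identity by analytic continuation, and
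for $n=1$ we obtain the following strengthening of \cite[Theorem 1.1]{GST} and
\cite[Theorem 1.1]{PT}.

\begin{cor}
On any surface with Euclidean ends, the scattering matrix at one nonzero frequency
determines $V$ and the gauge class of $X$, among real coefficients satisfying
\eqref{decay}. In particular, it determines every real potential
$V\in e^{-\gamma|z|}L^\infty(\R^2)$, $\gamma>0$.
\end{cor}

As far as we know, the last statement is new even for smooth potentials which
decay faster than every exponential.

The conditions on topology and decay in \cite{GST,PT} come from the method of
\cite{B}, which needs a holomorphic phase with a critical point at the place where
the coefficients are sought. We use no critical points and no stationary phase.
Our weights are $e^{\eta\cdot F}$, $\eta\in\R^2$, where $F$ is a harmonic map
asymptotic to $z$ in each end, and such a map always exists. Equality of the
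scattering matrices gives a map $T$ from solutions of the first equation to
solutions of the second. Moving $\eta$ in steps of size comparable to $\gamma$, we
continue $T$ to solutions of growth about $e^{\eta\cdot F}$, for every $\eta$. Let
$G_\eta$ be a right inverse of the first operator adapted to this weight. The
differences $G_\eta f-G_{\eta'}f$ are solutions, so $T$ can be applied to them.
Adding up the results as $\eta$ goes to infinity along rays, we show that $Tu(y)$
depends only on the values of $u$ on the finite set $F^{-1}(F(y))$. This leads to
$Tu=\Theta u$.

Several ingredients are borrowed. Convexified harmonic weights are used as in
\cite{GT,GST,PT}. The Paley--Wiener argument and the density of scattering
solutions follow \cite{M,UV,PSU,GST,PT}. The principle that exponential decay
connects real frequencies to large complex ones appears in \cite{N2,ER,GN,UV},
where it is carried out by analytic continuation of Faddeev's solutions and data.
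Comparing point evaluations of corresponding solutions, with jets supplied by
Runge approximation, is the approach of \cite{LLS}. The functional $\Lambda$ of
Section \ref{sec_loc} is in effect a mixed Green kernel for the two operators. A
kernel of this kind, whose flux through small spheres transfers solutions, is
central to the preprint \cite{O} on the anisotropic Calder\'on problem in
dimension at least three, where it is constructed and estimated by other means.
Finally, as in \cite{CLT}, the conformal structure is recovered before the lower
order terms.

Section \ref{sec_harm} collects the facts we need about harmonic functions, and
Section \ref{sec_ce} contains the Carleman estimates. The scattering matrix and
the map $T$ are constructed in Section \ref{sec_scat}. The surface is determined
in Section \ref{sec_cgo} by means of complex geometric optics (CGO) solutions;
this section is not needed when the surface is known. Section \ref{sec_loc} proves
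a localization principle, which is applied near infinity in Section \ref{sec_inf}
and on the rest of the surface in Section \ref{sec_gauge}.

\section{Harmonic functions on a surface with Euclidean ends}\label{sec_harm}

We write $\Delta=d^*d$, $\Omega_R=\{r<R\}$, and $\|\cdot\|$, $(\cdot,\cdot)$ for
the norm and inner product of $L^2$. Fix a smooth $\chi:\R\to[0,1]$ equal to $0$
on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and put $\chi_R=\chi(r-R)$. Adding a
point $e_k$ to each end, with local coordinate $1/z$, gives a compact Riemann
surface $\widehat M$.

\subsection{The weights}

\begin{lemma}\label{weights}
{\rm(i)} There is a harmonic function $F:M\to\C=\R^2$, unique up to a constant,
such that $F-z$ is bounded on each end. On $E_k$ one has
$F=z+\mathrm{const}+O(r^{-1})$ and $dF=dz+O(r^{-2})$, and $h:=\Re F$ is the real
part of a holomorphic function $\Phi=z+\mathrm{const}+O(z^{-1})$ whose constant
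term is real.

{\rm(ii)} For $s\in\R^N$ let $A_s=2\pi(s_1+\dots+s_N)/\int_Mr^{-4}$. There is a
smooth real function $\phi_s$ with bounded gradient such that
$-\Delta\phi_s=A_sr^{-4}$, and $\phi_s=s_k\log r+O(1)$ on $E_k$.
\end{lemma}

\begin{proof}
The form $\Delta u\,\mathrm{dvol}$ is conformally invariant. Hence every smooth
$2$-form on $\widehat M$ with integral zero equals $\Delta u\,\mathrm{dvol}$ for
some $u\in C^\infty(\widehat M)$. Let $\ell=s_k\log r$ on $E_k$. The forms
$\Delta(\chi_2z)\,\mathrm{dvol}$ and
$(A_sr^{-4}+\Delta(\chi_2\ell))\,\mathrm{dvol}$ are smooth on $\widehat M$ and have
integral zero. Subtracting the corresponding functions $u$ from $\chi_2z$ and
$\chi_2\ell$ gives $F$ and $\phi_s$. The expansions hold because $F-z$ is harmonic
on the disc $E_k\cup\{e_k\}$. Uniqueness holds because bounded harmonic functions
extend to $\widehat M$.
\end{proof}

Fix $R_0\geq2$ such that $|dF-dz|\leq\frac12$ for $r\geq R_0$. In that region
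$|d(\eta\cdot F)|\geq|\eta|/2$.

\subsection{A criterion for conformal equivalence}

\begin{lemma}\label{criterion}
Let $M_1,M_2$ have $N$ Euclidean ends. Suppose that for all
$\omega_1,\dots,\omega_N\in S^1$, the real harmonic functions $h_j$ on $M_j$ with
$h_j-\Re(\omega_kz)$ bounded on every $E_k$ can be normalized so that $h_1=h_2$ on
all the ends. Then there is a biholomorphism $M_1\to M_2$ equal to the identity on
the ends.
\end{lemma}

\begin{proof}
Changing the sign of $\omega_1$ and subtracting, we find real harmonic functions
$a_j,b_j$ on $\widehat M_j\setminus\{e_1\}$ with $a_j+ib_j=z+O(1)$ on $E_1$, such
that $a_1=a_2$ and $b_1=b_2$ on the ends. The meromorphic form $\p a_j$ has exactly
one pole, which is double and lies at $e_1$. The meromorphic function
$f_j=\p b_j/\p a_j$ equals $-i$ at $e_1$.

If $f_1$ is constant, then so is $f_2$, and $\pi_j=a_j+ib_j$ is a meromorphic
function of degree one. We take $\pi_2^{-1}\circ\pi_1$.

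Otherwise put $q_j=df_j/\p a_j$. The pair $(f_1,q_1)$ satisfies an irreducible
polynomial equation. The pair $(f_2,q_2)$ satisfies it on the ends, and hence
everywhere. Let $\Sigma$ be the compact Riemann surface of this equation, with
coordinate functions $f,q$. We obtain nonconstant holomorphic maps
$\pi_j:\widehat M_j\to\Sigma$ which agree on the ends, and $\p a_j=\pi_j^*(df/q)$.
The form $df/q$ has a pole at $\pi_j(e_1)$, say of order $p$. A preimage of this
point with ramification index $e$ is a pole of $\p a_j$ of order $e(p-1)+1$. So
$e_1$ is the only preimage, and $e(p-1)=1$. Thus $\pi_j$ has degree one, and again
we take $\pi_2^{-1}\circ\pi_1$.
\end{proof}

\section{Carleman Estimates and Weighted Solvability}\label{sec_ce}

Put $P=L_{X,V}-\la^2=\Delta-\la^2+Q$. The operator $Q$ is symmetric, and by
\eqref{decay}
\[ |Qu|\leq Ce^{-\gamma r}(|u|+|du|). \]
If $u$ and $Pu$ are in $L^2_{loc}$, then $u\in H^2_{loc}$. If $Pu=0$, then
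$u\in W^{2,p}_{loc}$ for all $p<\infty$, and so $u\in C^1$. We will use two
standard interior estimates. Let $\tau\geq1$. If $\phi$ is real and
$|d\phi|\leq C_0\tau$ on an open set $B$, then Caccioppoli's inequality reads
\begin{equation}\label{cacc}
\|e^{-\phi}du\|_{L^2(B')}\leq C\big(\tau\|e^{-\phi}u\|_{L^2(B)}
+\tau^{-1}\|e^{-\phi}Pu\|_{L^2(B)}\big),
\end{equation}
where $C$ depends on $C_0$ and on a lower bound for $\dist(B',M\setminus B)$. If
$Pu=0$ on the ball $B(y,1/\tau)$, then by scaling
\begin{equation}\label{point}
|u(y)|\leq C\tau^{2/p}\|u\|_{L^p(B(y,1/\tau))},\qquad p\geq2 .
\end{equation}

For $\eta\in\R^2$ and $a\in\R$ define
\[
L^2_{\eta,a}=e^{\eta\cdot F+ar}L^2,\qquad H^k_{\eta,a}=e^{\eta\cdot F+ar}H^k,\qquad
\cN(\eta,a)=\{u\in L^2_{\eta,a}: Pu=0\},
\]
and $\|u\|_{\eta,a}=\|e^{-\eta\cdot F-ar}u\|$. The dual of $L^2_{\eta,a}$ is
$L^2_{-\eta,-a}$, and $C_0^\infty$ is dense in $H^2_{\eta,a}$. By interior
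estimates, the $H^2_{\eta,a}$ norm of $u$ is controlled by
$\|u\|_{\eta,a}+\|Pu\|_{\eta,a}$, for fixed $\eta,a$. Since $|F|\leq r+C$,
\begin{equation}\label{shift}
\|u\|_{\eta,a+\delta}\leq e^{C\delta}\|u\|_{\eta',a}\qquad\text{if }|\eta-\eta'|\leq\delta .
\end{equation}
We abbreviate $|v|_\varphi=|dv|+(1+|d\varphi|)|v|$.

\subsection{Carleman estimates}
No condition is imposed below on the critical points of the weight.

\begin{proposition}\label{carleman}
{\rm(i)} For every $R$ there is $C$ such that, for all real harmonic $\varphi$ on
$M$ and all $v\in H^2$ compactly supported in $\Omega_R$,
\begin{equation}\label{ce_compact}
\|e^{-\varphi}|v|_\varphi\|\leq C\|e^{-\varphi}Pv\| .
\end{equation}
{\rm(ii)} There is $A_0\geq1+\la^2$ with the following property. Fix $s$ with
$A_s\geq A_0$, and $0<\eps<\gamma$. Put $\tau=|\eta|$, $\varphi=\eta\cdot F$,
$\mu=e^{\phi_s+A_sr/\tau}$ and $\tilde\mu=\mu+e^{\eps(r-4\tau)}$. Then for large
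$\tau$ and all $v\in H^2_{\eta,-\eps}$,
\begin{equation}\label{ce_fine}
\|r^{-2}\mu e^{-\varphi}|v|_\varphi\|\leq C\|\tilde\mu e^{-\varphi}Pv\|,
\end{equation}
with $C$ independent of $\eta$. In particular, for such $\eta$ and $v$,
\begin{equation}\label{ce}
\|e^{-\varphi}|v|_\varphi\|\leq C\|Pv\|_{\eta,-\eps}.
\end{equation}
\end{proposition}

The proof combines two lemmas. The first will be used for $r\leq16\tau$ and the
second for $r\geq\tau$.

\begin{lemma}\label{bochner}
Let $K_g$ be the Gauss curvature. For smooth real $\phi$ and $v\in C_0^\infty(M)$,
\[
\|e^\phi\Delta v\|^2\geq2\int(K_g-\Delta\phi)e^{2\phi}|dv|^2,\qquad
\|e^\phi dv\|^2\geq\int(|d\phi|^2-\Delta\phi)e^{2\phi}|v|^2 .
\]
\end{lemma}

\begin{proof}
We may take $v$ real and scalar. For any metric on a surface, Bochner's formula
and $|\nabla^2v|^2\geq\frac12|\Delta v|^2$ give $\int|\Delta v|^2\geq2\int K|dv|^2$.
The first inequality is this one for the metric $e^{-2\phi}g$, whose curvature is
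$e^{2\phi}(K_g-\Delta\phi)$. For the second, put $w=e^\phi v$ and integrate by
parts: $\|dw-w\,d\phi\|^2=\|dw\|^2+\int(|d\phi|^2-\Delta\phi)w^2$.
\end{proof}

\begin{lemma}\label{outer}
Let $0\leq a<b<\gamma$, and write $x=(x_1,x_2)$ for the real coordinates on $E_k$.
There are $R_1$ and $C$ such that for all $\eta\in\R^2$ and
$v\in C_0^\infty(E_k\cap\{r>R_1\})$,
\[ \|e^{-\eta\cdot x+ar}(|v|+|dv|)\|\leq C\|e^{-\eta\cdot x+br}Pv\| . \]
\end{lemma}

\begin{proof}
The term $Qv$ can be absorbed when $R_1$ is large, so it is enough to treat
$\Delta-\la^2$ on $\R^2$. There are finitely many $\eta_i$ with $|\eta_i|<b$ and
$e^{a|x|}\leq\sum_ie^{\eta_i\cdot x}$. It is therefore enough to treat $a=0$, with
$b>0$ arbitrary.

For $q\in C_0^\infty(\R)$ and any $c\in\C$ one has $\sup|q|\leq\|q'-cq\|_{L^1}$, as
is seen by integrating from $-\infty$ if $\Re c\leq0$ and from $+\infty$ otherwise.
Applying this to $e^{\pm(\alpha+\beta)t/2}q$ gives
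\begin{equation}\label{ode}
\|e^{\alpha|t|}q\|_{L^2}\leq C_{\alpha,\beta}\|e^{\beta|t|}(q'-cq)\|_{L^2},
\qquad 0\leq\alpha<\beta,
\end{equation}
uniformly in $c$. Let $w=e^{-\eta\cdot x}v$, $f=e^{-\eta\cdot x}(\Delta-\la^2)v$ and
$D=\p_1+\eta_1$. After a Fourier transform in $x_2$ we have
$\hat f=-(D-c)(D+c)\hat w$, where $c^2=-(i\xi_2+\eta_2)^2-\la^2$. One application of
\eqref{ode} bounds $e^{b|x_1|/2}(D\pm c)\hat w$ for both signs, and a second bounds
$\hat w$. Hence $\|w\|+\|Dw\|\leq C\|e^{b|x|}f\|$. Since
$Dw=e^{-\eta\cdot x}\p_1v$, it only remains to exchange $x_1$ and $x_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{carleman}]
By density we may assume $v\in C_0^\infty$. For (i), take $\phi=-\varphi+\phi_s$.
When $A_s$ is large, Lemma \ref{bochner} gives
\[
\|e^\phi\Delta v\|^2\geq\tfrac12A_sR^{-4}\int e^{2\phi}\big(|dv|^2+(1+|d\phi|^2)|v|^2\big).
\]
Fix $s$ so that $(P-\Delta)v$ can be absorbed. As $\phi_s$ and $d\phi_s$ are
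bounded on $\Omega_R$, (i) follows.

For (ii), write $A=A_s$ and
\[
m=r^{-4}+(\tau r)^{-1},\qquad\phi=-\varphi+\log\mu,\qquad\psi=\phi+\tfrac12\log m .
\]
For $r\geq2$ we have $K_g=0$ and $-\Delta\phi=Am$. Also $-\Delta\log m\geq0$ there,
because $\log m$ is a convex function of $\log r$. On $\Omega_2$ we have
$m\geq1/16$ and $-\Delta\phi=A(m+O(\tau^{-1}))$, while $K_g$ and $\Delta\log m$ are
bounded. Thus $K_g-\Delta\phi\geq Am/2$ and $-\Delta\psi\geq m$ on $M$ when $A$ and
$\tau$ are large. Lemma \ref{bochner}, used with $\phi$ and then with $\psi$, yields
\begin{equation}\label{convex}
\|e^\phi\Delta v\|^2\geq A\|e^\psi dv\|^2\geq
\frac A2\int e^{2\psi}\big(|dv|^2+(m+|d\psi|^2)|v|^2\big).
\end{equation}
On the other hand
\[
|e^\phi(P-\Delta)v|^2\leq Ce^{2\psi}\big(|dv|^2+m^{-1}|v|^2\big),
\]
since $m^{-1}e^{-2\gamma r}\leq r^4e^{-2\gamma r}$. The form $d\psi+d\varphi$ is
bounded by a constant depending only on $s$. So $|d\psi|\geq\tau/3$ for $r\geq R_0$
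once $\tau$ is large in terms of $s$. Using $m\geq R_0^{-4}$ for $r\leq R_0$ and
$m^{-1}\leq\tau r$ elsewhere, we find $m^{-1}\leq C(m+|d\psi|^2)$ for
$r\leq16\tau$. The last two constants $C$ do not depend on $s$ or $\tau$. Hence, if
$A_0$ is large enough, \eqref{convex} absorbs $(P-\Delta)v$ except for the
contribution of $|v|$ on $\{r>16\tau\}$.

From here on constants may depend on $s$ and $\eps$. We have
$1+|d\varphi|^2\leq C(m+|d\psi|^2)$ and $e^\psi\geq r^{-2}\mu e^{-\varphi}$. So the
left side $J$ of \eqref{ce_fine} satisfies
\[ J\leq C\|\mu e^{-\varphi}Pv\|+C\|\mu e^{-\varphi}v\|_{L^2(r>16\tau)} . \]
For large $\tau$ we have $\mu\leq Ce^{\eps r/4}$. On $E_k\cap\{r\geq\tau\}$ the
function $\varphi-\eta\cdot x$ is within $O(1)$ of a constant. Applying Lemma
\ref{outer} to $\chi_\tau v$ in each end, we obtain
\begin{align*}
\|\mu e^{-\varphi}v\|_{L^2(r>16\tau)}
&\leq Ce^{-4\eps\tau}\|\chi_\tau v\|_{\eta,-\eps/2}\\
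&\leq Ce^{-4\eps\tau}\|Pv\|_{\eta,-\eps}
+Ce^{-3\eps\tau}\|e^{-\varphi}|v|_\varphi\|_{L^2(\tau<r<\tau+1)} .
\end{align*}
The last term is at most $C\tau^Ce^{-3\eps\tau}J$ and can be absorbed. This proves
\eqref{ce_fine}. To get \eqref{ce}, take all $s_k\geq2$ and note that
$\tilde\mu\leq Ce^{\eps r}$.
\end{proof}

Away from the critical points of $\varphi$ there is a gain of integrability.

\begin{lemma}\label{L8}
Let $B'\Subset B$ be small coordinate discs, and let $\varphi$ be harmonic with
$c\tau\leq|d\varphi|\leq c^{-1}\tau$ on $B$. Then for $v\in H^2(B)$,
\[
\tau\|e^{-\varphi}v\|_{L^8(B')}\leq
C\big(\|e^{-\varphi}Pv\|_{L^2(B)}+\|e^{-\varphi}|v|_\varphi\|_{L^2(B)}\big),
\]
where $C$ depends on $\varphi$ and $\tau$ only through $c$.
\end{lemma}

\begin{proof}
After multiplying by a cutoff, it suffices to prove
$\tau\|e^{-\varphi}v\|_{L^8}\leq C\|e^{-\varphi}\Delta v\|$ for $v$ compactly
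supported in $B$. Write $\varphi=\Re\Psi$ with $\Psi$ holomorphic on $B$. In a
holomorphic coordinate,
$\p_{\bar z}(e^{-\Psi}\p_zv)=e^{-\Psi}\p_{\bar z}\p_zv$. So the $H^1$ norm of
$e^{-\Psi}\p_zv$ is at most $C\|e^{-\varphi}\Delta v\|$. The same is true of
$e^{-\bar\Psi}\p_{\bar z}v$, and Sobolev embedding gives
$\|e^{-\varphi}dv\|_{L^8}\leq C\|e^{-\varphi}\Delta v\|$. Since $\varphi$ is harmonic,
$\int\langle d(e^{-8\varphi}|v|^8),d\varphi\rangle=0$, and therefore
\[ \int|d\varphi|^2e^{-8\varphi}|v|^8\leq\int|d\varphi|e^{-8\varphi}|v|^7|dv| . \]
By H\"older's inequality,
$\tau\|e^{-\varphi}v\|_{L^8}\leq C\|e^{-\varphi}dv\|_{L^8}$.
\end{proof}

\subsection{Decay, density and solvability}
The next results hold for every $\eta$, large or not.

\begin{lemma}\label{rellich}
Let $v\in L^2_{\eta,-a}$, where either $a>0$, or $a=0$ and $\eta=0$.

{\rm(i)} If $Pv\in L^2_{\eta,-b}$, then $v\in H^2_{\eta,-b'}$ for all $b'<b$.

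{\rm(ii)} If $Pv$ has compact support, then $v$ vanishes on every unbounded
component of $M\setminus\supp Pv$. In particular $Pv=0$ implies $v=0$.
\end{lemma}

\begin{proof}
(i) We may assume $a<b$, so that $v\in H^2_{\eta,-a}$. Let $c=\min(b,a+\gamma)$. By
iteration it suffices to show that $v\in L^2_{\eta,-c'}$ for all $c'<c$. Regard the
restriction $w$ of $\chi_2v$ to one end as a function on $\R^2$, and let
$f=(\Delta-\la^2)w$. Then $e^{-\eta\cdot x+c|x|}f\in L^2$. The transform
$\hat f(\zeta)=\int e^{-\zeta\cdot x}f\,dx$ is holomorphic in the tube
$\mathcal T=\{\zeta=\nu+i\xi:|\nu-\eta|<c\}$, and $\hat f=-p\hat w$ on
$\{\nu=\eta\}$, where $p=\zeta\cdot\zeta+\la^2$.

Since $\la\neq0$, the differential $dp$ does not vanish on the complex curve
\[ \{p=0\}=\{\nu\cdot\xi=0,\ |\xi|^2=|\nu|^2+\la^2\}. \]
The part of this curve in $\mathcal T\cap\{\nu\neq0\}$ consists of the two
connected sheets $\xi=\pm(|\nu|^2+\la^2)^{1/2}\nu^\perp/|\nu|$. If $|\eta|<c$, the
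remaining circle $\{\nu=0,|\xi|=|\la|\}$ lies in the closure of each sheet. When
$a>0$, the identity $\hat f=-p\hat w$ holds between holomorphic functions for
$|\nu-\eta|<a$, so $\hat f$ vanishes on an open subset of each sheet. When $a=0$
and $\eta=0$, the condition $\hat w\in L^2$ forces $\hat f$ to vanish on the
circle, and the curve is connected in $\mathcal T$. In both cases $\hat f=0$ on
$\{p=0\}\cap\mathcal T$.

Thus $\hat f/p$ is holomorphic in $\mathcal T$. As $|p|\geq1$ for large $|\xi|$, it
is bounded in $L^2(d\xi)$, locally uniformly in $\nu$. By the Paley--Wiener theorem
for tubes \cite[Chapter III]{SW}, $e^{-\nu\cdot x}w\in L^2$ whenever
$|\nu-\eta|<c$. This gives the claim.

(ii) By (i) and \eqref{shift}, $v\in H^2_{\eta',-\gamma/2}$ for every $\eta'$. For a
unit vector $\theta$ and large $t$, \eqref{ce} gives
$\|e^{-t\theta\cdot F}v\|\leq Ce^{tc_0}$, where $c_0$ bounds $|F|$ on $\supp Pv$.
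Letting $t\to\infty$ and varying $\theta$, we see that $v=0$ where $|F|>c_0$. We
conclude by unique continuation for the inequality $|\Delta v|\leq C(|v|+|dv|)$,
which holds for vector valued functions \cite{Ar}.
\end{proof}

\begin{lemma}\label{fixed}
Let $\eta\in\R^2$ and $0<\eps<\gamma$. Then
\begin{equation}\label{ce_fixed}
\|v\|_{\eta,-\eps/2}\leq C_{\eta,\eps}\|Pv\|_{\eta,-\eps},\qquad v\in H^2_{\eta,-\eps}.
\end{equation}
If $\eps\leq a<b$, every element of $\cN(\eta,a)$ is a limit in $L^2_{\eta,b}$ of
elements of $\cN(\eta,\eps)$.
\end{lemma}

\begin{proof}
Lemma \ref{outer} gives
$\|v\|_{\eta,-\eps/2}\leq C\|Pv\|_{\eta,-\eps}+C\|v\|_{H^1(\Omega_R)}$ for some $R$.
Suppose that $\|v_i\|_{\eta,-\eps/2}=1$ and $\|Pv_i\|_{\eta,-\eps}\to0$. The
sequence is bounded in $H^2_{loc}$, so a subsequence converges in $H^1(\Omega_R)$
and weakly in $L^2_{\eta,-\eps/2}$. Its limit is a nonzero element of
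$\cN(\eta,-\eps/2)$, contrary to Lemma \ref{rellich}. This proves \eqref{ce_fixed}.

Let $f\in L^2_{-\eta,-b}$ be orthogonal to $\cN(\eta,\eps)$. That space is the
annihilator of $PC_0^\infty\subset L^2_{-\eta,-\eps}$, so $f=\lim Pv_i$ in
$L^2_{-\eta,-\eps}$ with $v_i\in C_0^\infty$. By \eqref{ce_fixed}, $f=Pv$ with
$v\in L^2_{-\eta,-\eps/2}$. By Lemma \ref{rellich}, $v\in H^2_{-\eta,-a}$. Hence
$(f,u)=(v,Pu)=0$ for all $u\in\cN(\eta,a)$, and the Hahn--Banach theorem finishes
the proof.
\end{proof}

These estimates give solvability in the usual way. If $\omega$ is a positive
continuous weight on an open set $\Omega$, then the Riesz representation theorem
shows that
\begin{equation}\label{duality}
|(v,f)|\leq C_f\|\omega Pv\|\ \text{ for all }v\in C_0^\infty(\Omega)
\quad\Longrightarrow\quad
Pu=f\ \text{ for some $u$ with }\|\omega^{-1}u\|\leq C_f .
\end{equation}
The solution which minimizes $\|\omega^{-1}u\|$ depends linearly on $f$.

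\section{Scattering and the Transfer of Solutions}\label{sec_scat}

\subsection{The scattering matrix}
The results of this subsection are standard; compare \cite{M,GST,PT}. We give the
proofs because our hypotheses are weaker. Let $f_\pm$ be smooth $\C^n$-valued
functions on the $N$ circles at infinity. We say that $u$ has data $(f_-,f_+)$ if
\[ u-\chi_2r^{-1/2}\big(e^{-i\la r}f_-+e^{i\la r}f_+\big)\in L^2(M). \]
The solutions of $Pu=0$ which have such data form the space $\cS$ of scattering
solutions. Note that $\cS\subset\cN(0,a)$ for all $a>0$.

\begin{proposition}\label{direct}
For each $f_-$ there is exactly one $u\in\cS$ with data of the form $(f_-,f_+)$,
and we define $S(\la)f_-=f_+$. For $b>0$ and $f\in L^2_{0,-b}$, the equation $Pu=f$
has exactly one solution $u=\cR f$ with data of the form $(0,f_+)$. The operator
$\cR:L^2_{0,-b}\to L^2_{0,b}$ is bounded.
\end{proposition}

\begin{proposition}\label{runge}
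{\rm(i)} If $0<a<b$, every element of $\cN(0,a)$ is a limit in $L^2_{0,b}$ of
scattering solutions.

{\rm(ii)} Let $U$ be $\Omega_R$ with $R>2$, or a finite union of small discs with
disjoint closures. Every solution of $Pu=0$ on $U$ is a limit in $H^2_{loc}(U)$ of
scattering solutions.

{\rm(iii)} The values of $u$ and $du$ at finitely many points can be prescribed
arbitrarily with $u\in\cS$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{direct}]
Suppose that $u,u'$ have data $f_\pm,f'_\pm$ and that $Pu,Pu'\in L^2_{0,-b}$. The
$L^2$ remainders then lie in $H^2$, so their Cauchy data on $\{r=R\}$ tend to zero
in $L^2$ along a sequence $R\to\infty$. Green's formula gives
\begin{equation}\label{pairing}
(Pu,u')-(u,Pu')=-2i\la\int\big(f_+\cdot\overline{f'_+}-f_-\cdot\overline{f'_-}\big).
\end{equation}
Thus a scattering solution with $f_-=0$ lies in $L^2$, and vanishes by Lemma
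\ref{rellich}. This proves both uniqueness statements.

To construct $\cR$ we may assume $b<\gamma/2$. As $\delta\downarrow0$, the resolvent
$(\Delta-(\la+i\delta)^2)^{-1}$ of $\R^2$ converges in norm as an operator
$e^{-b|x|}L^2\to e^{b\langle x\rangle/2}H^2$, and functions in the range of the
limit have data $(0,f_+)$; see \cite{Ag,M}. The operator $L_{X,V}$ is self-adjoint
on $H^2$. Let $u_\delta=(L_{X,V}-(\la+i\delta)^2)^{-1}f$. Expressing
$\chi_2u_\delta$ in each end by the free resolvent, we find
\[ \|u_\delta\|_{H^2_{0,b/2}}\leq C\big(\|f\|_{0,-b}+\|u_\delta\|_{H^1_{0,b}}\big). \]
The inclusion $H^2_{0,b/2}\subset H^1_{0,b}$ is compact. If
$\|u_\delta\|_{H^1_{0,b}}/\|f\|_{0,-b}$ were not bounded uniformly in $f$ as
$\delta\to0$, a normalized subsequence would converge to a nonzero scattering
solution with $f_-=0$. So this quotient is bounded, and a subsequence of $u_\delta$
converges to the required $\cR f$.

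Finally, given $f_-$, let $u_0$ be in each end the superposition of free plane
waves with this $f_-$, and take $u=\chi_2u_0-\cR P(\chi_2u_0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{runge}]
Let $f\in L^2_{0,-b}$ be orthogonal to $\cS$, and let $v=\cR f$. By Proposition
\ref{direct} with $-\la$ in place of $\la$, the datum $f'_+$ of $u'\in\cS$ is
arbitrary. So \eqref{pairing} shows that $v\in L^2$. By Lemma \ref{rellich},
$v\in H^2_{0,-a}$, and hence $f=Pv$ is orthogonal to $\cN(0,a)$. This proves (i). If
$f$ is compactly supported in $U$, then so is $v$, by Lemma \ref{rellich}(ii). Then
$f$ is orthogonal to all solutions on $U$. This gives approximation in
$L^2_{loc}(U)$, and therefore in $W^{2,p}_{loc}(U)$ for all $p<\infty$.

For (iii), rescale a disc of radius $\rho$ in a holomorphic coordinate to the unit
disc. As $\rho\to0$, the solutions of the rescaled equation with affine boundary
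values converge in $W^{2,4}\subset C^1$ to those affine functions. So for small
$\rho$ every $1$-jet at the centre is attained by a local solution. By (ii), the
jets of scattering solutions form a dense subspace of a finite dimensional space,
and hence fill it.
\end{proof}

\subsection{The transfer operators}
For the rest of the paper we assume the hypotheses of Theorem \ref{main}. Objects
attached to $(M_j,g_j,X_j,V_j)$ carry the index $j$. A function supported in the
ends is regarded as living on either surface. Put
$\cN_j(\eta)=\bigcup_{a<\gamma/2}\cN_j(\eta,a)$.

\begin{proposition}\label{transfer}
For every $\eta\in\R^2$ and $u\in\cN_1(\eta)$ there is a unique
$T_\eta u\in\cN_2(\eta)$ such that $T_\eta u-\chi_2u\in H^2_{\eta,-\gamma/2}$. The
linear map $T_\eta:\cN_1(\eta,a)\to\cN_2(\eta,a)$ is bounded for $0<a<\gamma/2$. If
$|\eta-\eta'|<\gamma/2$, then $T_\eta=T_{\eta'}$ on $\cN_1(\eta)\cap\cN_1(\eta')$.
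\end{proposition}

\begin{proof}
Let $u\in\cN_1(\eta,a)$ with $a<\gamma/2$. Call a solution of $P_2u'=0$ an
$\eta$-partner of $u$ if $w=u'-\chi_2u$ lies in $L^2_{\eta,-c}$ for some $c>0$. We
have
\[ -P_2w=[\Delta,\chi_2]u+Q_2(\chi_2u)-\chi_2Q_1u\in L^2_{\eta,a-\gamma}. \]
By Lemmas \ref{rellich} and \ref{fixed}, a partner is unique and satisfies
\begin{equation}\label{partner}
w\in H^2_{\eta,-\gamma/2},\qquad\|w\|_{\eta,-\gamma/4}\leq C_{\eta,a}\|u\|_{\eta,a}.
\end{equation}
In view of \eqref{shift}, all the assertions follow once partners are shown to
exist. Moreover \eqref{partner} shows that the elements of $\cN_1(\eta,a)$ which
have a partner form a closed subspace, for each $a<\gamma/2$.

Let $u\in\cS_1$. Since $S_1(\la)=S_2(\la)$, some $u'\in\cS_2$ has the same data.
Then $w\in L^2$, and Lemma \ref{rellich}(i) shows that $u'$ is a $0$-partner of $u$.
By Proposition \ref{runge}(i), every element of $\cN_1(0)$ has a $0$-partner.

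Suppose that $T_\eta$ exists, and let $|\eta'-\eta|\leq\gamma/8$. If
$u\in\cN_1(\eta',\gamma/8)$, then $u\in\cN_1(\eta,\gamma/4)$ and
\[ T_\eta u-\chi_2u\in L^2_{\eta,-\gamma/2}\subset L^2_{\eta',-3\gamma/8}. \]
So $T_\eta u$ is an $\eta'$-partner of $u$. By the density statement of Lemma
\ref{fixed}, every element of $\cN_1(\eta')$ has an $\eta'$-partner. Any point of
$\R^2$ is reached from $0$ in finitely many such steps.
\end{proof}

From now on we fix $\eps=\gamma/16$.

\section{CGO Solutions and the Conformal Structure}\label{sec_cgo}

\begin{proposition}\label{conformal}
There is a biholomorphism $\kappa:M_1\to M_2$ equal to the identity on the ends.
\end{proposition}

We will verify the hypothesis of Lemma \ref{criterion}, using solutions whose form
is prescribed only in the ends. In the next lemma $M$ is either surface, and
$h,\Phi$ are as in Lemma \ref{weights}.

\begin{lemma}\label{cgo}
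Fix a sign, vectors $a_k\in\R^n$, and $l\in\mathbb Z^N$ with $A_l\geq A_0$. Let
$u_0$ be the function equal to
\[ a_kz^{l_k}\exp\Big(\pm\Big(\tau\Phi-\frac{\la^2\bar z}{4\tau}\Big)\Big)\quad\text{on }E_k, \]
or its complex conjugate. For large $\tau$ there is a solution
$u=\chi_{R_0}u_0+w$ of $Pu=0$ such that $\|u\|_{(\pm\tau,0),\eps}\leq C$ and
\[
\big\|e^{\mp\tau h}(|w|+\tau^{-1}|dw|)\big\|_{L^2(E_k\cap\{R<r<2R\})}\leq CR^{l_k},
\qquad 2R_0\leq R\leq\tau .
\]
\end{lemma}

\begin{proof}
We treat the upper sign without conjugation; the other cases are the same. Since
$\Delta=-4\p_z\p_{\bar z}$ in the ends,
$(\Delta-\la^2)u_0=\la^2(\Phi'-1+l_k/(\tau z))u_0$. Hence $f=P(\chi_{R_0}u_0)$ is
supported in $\{r\geq R_0\}$ and satisfies
\[
e^{-\tau h}|f|\leq Cr^{l_k}e^{\la^2r/(4\tau)}\big(r^{-2}+(\tau r)^{-1}+\tau e^{-\gamma r}\big)
\quad\text{on }E_k .
\]
Take $s=l$ in Proposition \ref{carleman}. As $A_l\geq1+\la^2$,
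\[
\|r^2\mu^{-1}e^{-\tau h}f\|\leq
C\|e^{-r/\tau}(1+r/\tau+\tau r^2e^{-\gamma r})\|\leq C\tau .
\]
Apply \eqref{ce_fine} with $\varphi=-\tau h$. Since $|v|_\varphi\geq\tau|v|/2$ on
$\supp f$, we get $|(v,f)|\leq C\|\tilde\mu e^{\tau h}Pv\|$. By \eqref{duality} there
is $w$ with $Pw=-f$ and $\|\tilde\mu^{-1}e^{-\tau h}w\|\leq C$. Now
$\tilde\mu\leq Ce^{\eps r}$ everywhere, and $\tilde\mu\leq Cr^{l_k}$ on
$E_k\cap\{r\leq3\tau\}$. These bounds and \eqref{cacc} give the two estimates.
\end{proof}

\begin{proof}[Proof of Proposition \ref{conformal}]
On $E_k$ write $\Phi_1-\Phi_2=c_k+\Psi_k$, where $c_k\in\R$ and $\Psi_k=O(z^{-1})$.
Adding a constant to $h_2$, we arrange that $\max_kc_k=0$. Let $m\geq1$ be an
integer such that
\[ \Psi_k=b_kz^{-m}+O(z^{-m-1})\quad\text{for all }k, \]
where the $b_k\in\C$ may vanish. The choice $m=1$ is always possible. Put
$R=\tau^{1/m}$ and $\eta=(\tau,0)$. Then $e^{\tau(h_1-h_2)}\leq Ce^{\tau c_k}$ on
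$E_k\cap\{r\geq R\}$.

Let $u_j$ be solutions on $M_j$ given by Lemma \ref{cgo}, with leading terms
\[
u_{1,0}=a_kz^{l_k}e^{\tau\Phi_1-\la^2\bar z/(4\tau)},\qquad
\overline{u_{2,0}}=a_kz^{l'_k}e^{-\tau\Phi_2+\la^2\bar z/(4\tau)} .
\]
The only restriction on the exponents is that $\sum l_k$ and $\sum l'_k$ be large.
Put $p_k=l_k+l'_k$ and $\beta=\chi(r/R-1)$. We have
$T_\eta u_1-\beta u_1\in H^2_{\eta,-\gamma/2}$ and $u_2\in\cN_2(-\eta,\eps)$.
Integration by parts on $M_2$ therefore gives
\[
0=(P_2(\beta u_1),u_2)=([\Delta,\beta]u_1,u_2)+(Q_2(\beta u_1)-\beta Q_1u_1,u_2).
\]
By \eqref{cacc}, the end $E_k$ contributes $O(\tau e^{\tau c_k}e^{-\gamma R/2})$ to
the last term. The other term is an integral over the annuli $\{R<r<2R\}$. There
\[
[\Delta,\beta]u_1=(\Delta\beta)u_1-4\p_{\bar z}\beta\,\p_zu_1-4\p_z\beta\,\p_{\bar z}u_1
=-4\tau(\p_{\bar z}\beta)u_{1,0}+e^{\tau h_1}O_{L^2}(\tau R^{l_k-1})
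\]
and $u_2=u_{2,0}+e^{-\tau h_2}O_{L^2}(R^{l'_k})$. So $E_k$ contributes to it
\[
-4\tau e^{\tau c_k}\Big(|a_k|^2\int(\p_{\bar z}\beta)\,z^{p_k}e^{\tau\Psi_k(z)}\,dx
+O(R^{p_k})\Big).
\]
Substitute $z=R\zeta$. Then $\tau\Psi_k(R\zeta)\to b_k\zeta^{-m}$ uniformly for
$1\leq|\zeta|\leq2$, and Stokes' formula gives, as $\tau\to\infty$,
\begin{equation}\label{residues}
\sum_{k=1}^Ne^{\tau c_k}R^{p_k+1}
\Big(|a_k|^2\Res_{\zeta=0}\big(\zeta^{p_k}e^{b_k\zeta^{-m}}\big)+o(1)\Big)=0 .
\end{equation}

Suppose that some $c_k$ is negative. Take $m=1$ and $|a_k|=1$ for all $k$. Take
$l_k=-1$, $l'_k=0$ when $c_k=0$, and $l_k,l'_k$ large when $c_k<0$. The left side of
\eqref{residues} then tends to the number of $k$ with $c_k=0$, which is positive.
This contradiction shows that all $c_k$ vanish.

Suppose next that some $\Psi_k$ is not identically zero. Choose $m$ so that
$b_{k_0}\neq0$ for some $k_0$. Take $|a_{k_0}|=1$, $a_k=0$ for $k\neq k_0$, and
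$p_k=mq-1$ for all $k$, with $q$ a large integer. Then \eqref{residues} gives
$b_{k_0}^q/q!=0$, again a contradiction.

Thus $h_1=h_2$ on all the ends. Replacing the coordinate $z$ of $E_k$ by
$\omega_kz$ on both surfaces does not affect our hypotheses. So Lemma
\ref{criterion} applies.
\end{proof}

Write $\kappa^*g_2=\sigma g_1$, so that $\sigma=1$ on the ends. In dimension two,
\[
\sigma\,\kappa^*(P_2u)=(L_{\kappa^*X_2,\tilde V}-\la^2)\kappa^*u,\qquad
\tilde V=\la^2+\sigma(\kappa^*V_2-\la^2),
\]
where the operator on the right is formed with $g_1$. Its coefficients satisfy
\eqref{decay}, and its scattering matrix is $S_2(\la)$. It therefore remains to
prove Theorem \ref{main} when $(M_1,g_1)=(M_2,g_2)=(M,g)$, which we assume from now
on. We write $T=T_0$. For $u\in\cS_1$, the function $Tu$ is the unique element of
$\cS_2$ with $Tu-u\in L^2$.

\section{A Localization Principle}\label{sec_loc}

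The result of this section will be used with two different maps $F$. So here
$\Omega\subset M$ is any open set, and $F:\Omega\to\R^d$ is any smooth map such that
$Z=F^{-1}(0)$ is finite and $dF$ is injective at each point of $Z$. A unit vector
$\theta\in\R^d$ is called \emph{regular} if $d(\theta\cdot F)\neq0$ at each point of
$Z$. Regular vectors are dense in the unit sphere. The subscript $c$ denotes
compact support.

\begin{proposition}\label{localization}
Let $\Lambda_\eta:L^2_c(\Omega)\to\C^n$, $\eta\in\R^d$, be continuous linear maps
with the following properties.
\begin{itemize}
\item[(a)] For large $|\eta|$ and $|\eta'-\eta|\leq\eps$,
\[ |\Lambda_{\eta'}f-\Lambda_\eta f|\leq
C|\eta|^2\big(\|e^{-\eta\cdot F}f\|+\|e^{-\eta'\cdot F}f\|\big). \]
\item[(b)] For $v\in H^2_c(\Omega)$ and large $|\eta|$, one has
$|\Lambda_\eta P_1v|\leq C_v|\eta|^2\sup_{\supp v}e^{-\eta\cdot F}$.
\item[(c)] For each regular $\theta$ there is a neighbourhood of $Z$ such that, for
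large $t$ and all $f$ supported in it,
\[ |\Lambda_{(t+\eps)\theta}f-\Lambda_{t\theta}f|\leq
C_\theta t^{-3/4}\|e^{-t\theta\cdot F}f\|_{L^{8/7}} . \]
\end{itemize}
Then there is a linear map $\Lambda:L^2_c(\Omega\setminus Z)\to\C^n$ such that
\begin{equation}\label{limit}
\Lambda f=\lim_{t\to\infty}\Lambda_{t\theta}f\qquad
\text{whenever }\theta\cdot F>0\text{ on }\supp f .
\end{equation}
Moreover, if $P_1u=0$ in $\Omega$ and $u=0$ on $Z$, then $\Lambda P_1(\beta u)=0$ for
every $\beta\in C_0^\infty(\Omega)$ equal to $1$ near $Z$.
\end{proposition}

\begin{proof}
If $\theta\cdot F\geq c>0$ on $\supp f$, the limit in \eqref{limit} exists by (a).
Suppose that also $\theta'\cdot F\geq c$ there. Then $\eta\cdot F\geq ct$ on
$\supp f$ for all $\eta$ in the segment from $t\theta$ to $t\theta'$. Dividing this
segment into $O(t)$ steps, we get
$\Lambda_{t\theta}f-\Lambda_{t\theta'}f=O(t^3e^{-ct})$. So the limit does not depend
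on $\theta$. Every point of $\Omega\setminus Z$ has a neighbourhood on which some
$\theta\cdot F$ is positive. We can therefore define $\Lambda$ by a partition of
unity subordinate to such neighbourhoods, and the independence of $\theta$ shows
that \eqref{limit} holds.

Applying the partition of unity to $v$ and using (b), we see that $\Lambda P_1v=0$
for all $v\in H^2_c(\Omega\setminus Z)$. Hence $\Lambda P_1(\beta u)$ does not depend
on $\beta$. Take $\beta_\rho=\chi(2-\dist(\cdot,Z)/\rho)$ with $\rho$ small, and put
$f_\rho=P_1(\beta_\rho u)=[P_1,\beta_\rho]u$. This function is supported where
$\rho\leq\dist(\cdot,Z)\leq2\rho$. Since $u$ is $C^1$ and vanishes on $Z$, we have
$|f_\rho|\leq C/\rho$. Consequently
\[ \|f_\rho\|\leq C,\qquad\|f_\rho\|_{L^{8/7}}\leq C\rho^{3/4}. \]

For each unit tangent vector $e$ at a point of $Z$ there is a regular $\theta$ with
$\theta\cdot dF(e)>0$. By compactness there are finitely many regular $\theta_i$
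and $c>0$ such that $\max_i\theta_i\cdot F\geq c\dist(\cdot,Z)$ near $Z$. Using
characteristic functions, split $f_\rho=\sum_if_{\rho,i}$ with
$\theta_i\cdot F\geq c\rho$ on $\supp f_{\rho,i}$. Fix a large $t_0$ and let
$t_m=t_0+m\eps$. By (c),
\[
|\Lambda f_{\rho,i}-\Lambda_{t_0\theta_i}f_{\rho,i}|\leq
C\rho^{3/4}\sum_{m\geq0}t_m^{-3/4}e^{-c\rho t_m}\leq C\rho^{1/2}.
\]
The functions $f_{\rho,i}$ are bounded in $L^2$ and their supports shrink to $Z$. So
they tend weakly to zero, and $\Lambda_{t_0\theta_i}f_{\rho,i}\to0$. The quantity
$\Lambda f_\rho$ thus tends to zero with $\rho$. Being independent of $\rho$, it
vanishes.
\end{proof}

\section{Identifiability near Infinity}\label{sec_inf}

\begin{proposition}\label{infinity}
There are $R>2$ and a matrix function $\Theta\in W^{2,4}_{loc}(\{r>R\})$ such that
$Tu=\Theta u$ on $\{r>R\}$ for all $u\in\cS_1$.
\end{proposition}

We return to the map $F$ of Lemma \ref{weights}. Fix a point $y$ in an end, and
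normalize $F$ by $F(y)=0$. In every end $F=z-z(y)+O(1)$, uniformly in $y$. If $r(y)$
is large, it follows that $Z=F^{-1}(0)$ lies in the discs $\{|z-z(y)|\leq C\}$ of
the ends, and on each of these discs $F$ is an injective immersion. So $Z$ has at
most one point in each end, and we are in the setting of Section \ref{sec_loc} with
$\Omega=M$. The constants below may depend on $y$.

For $f\in L^2_c(M)$ put $G_0f=\cR_1f$. For $\eta\neq0$ let $G_\eta f$ be the solution
of $P_1u=f$ of least norm in $L^2_{\eta,\eps}$. By \eqref{ce_fixed} and
\eqref{duality} it exists, and $\|G_\eta f\|_{\eta,\eps}\leq C_\eta\|f\|_{\eta,0}$.

\begin{lemma}\label{uniform}
For large $\tau=|\eta|$, all $f\in L^2_c(M)$ and all $u\in\cN_1(\eta,2\eps)$,
\begin{equation}\label{rough}
\|G_\eta f\|_{\eta,\eps}\leq C\|e^{-\eta\cdot F}f\|,\qquad
|T_\eta u(y)|\leq C\tau^2\|u\|_{\eta,2\eps}.
\end{equation}
If $\eta=\tau\theta$ with $\theta$ fixed and regular, and $f$ is supported in a small
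fixed neighbourhood of $Z$, then
\begin{equation}\label{sharp}
\|G_\eta f\|_{\eta,\eps}\leq C\tau^{-1}\|e^{-\eta\cdot F}f\|_{L^{8/7}},\qquad
|T_\eta u(y)|\leq C\tau^{1/4}\|u\|_{\eta,2\eps}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi=\eta\cdot F$. By \eqref{ce},
$\|e^\varphi|v|_\varphi\|\leq C\|P_1v\|_{-\eta,-\eps}$ for $v\in C_0^\infty$. In the
regular case, Lemma \ref{L8} bounds $\tau\|e^\varphi v\|_{L^8}$ near $Z$ by the same
quantity. Both estimates for $G_\eta$ now follow from \eqref{duality}.

The function $w=T_\eta u-u$ lies in $H^2_{\eta,-\eps}$ and solves
$P_2w=(Q_1-Q_2)u$. By \eqref{cacc},
$\|du\|_{\eta,2\eps}\leq C\tau\|u\|_{\eta,2\eps}$. So \eqref{ce} gives
$\|e^{-\varphi}|w|_\varphi\|\leq C\tau\|u\|_{\eta,2\eps}$. On a fixed small disc $B$
about $y$ we therefore have
\begin{equation}\label{Tlocal}
\|e^{-\varphi}|T_\eta u|_\varphi\|_{L^2(B)}\leq C\tau\|u\|_{\eta,2\eps}.
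\end{equation}
Since $\varphi=O(1)$ on $B(y,1/\tau)$, \eqref{point} with $p=2$ completes the proof
of \eqref{rough}. In the regular case, \eqref{Tlocal} and Lemma \ref{L8} give
$\|e^{-\varphi}T_\eta u\|_{L^8(B')}\leq C\|u\|_{\eta,2\eps}$ on a smaller disc, and we
use \eqref{point} with $p=8$.
\end{proof}

We would like to set $\Lambda_\eta f=T(G_0f-G_\eta f)(y)$, but for large $\eta$ no
single transfer operator is known to act on this difference. We build it from
small steps. For $|\eta-\eta'|\leq2\eps$ the function $G_\eta f-G_{\eta'}f$ lies in
$\cN_1(\eta,3\eps)$, and we put
\[ D(\eta,\eta')f=T_\eta(G_\eta f-G_{\eta'}f)(y). \]

\begin{lemma}\label{primitive}
There are continuous linear maps $\Lambda_\eta$, $\eta\in\R^2$, with $\Lambda_0=0$
and $\Lambda_{\eta'}-\Lambda_\eta=D(\eta,\eta')$ for $|\eta-\eta'|\leq\eps$. They
satisfy the hypotheses of Proposition \ref{localization}.
\end{lemma}

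\begin{proof}
For three points at mutual distances at most $2\eps$, the last assertion of
Proposition \ref{transfer} gives
\begin{equation}\label{cocycle}
D(\eta,\eta')+D(\eta',\eta'')=D(\eta,\eta'').
\end{equation}
For a positive integer $m\geq|\eta|/\eps$ define
\[ \Lambda_\eta=\sum_{i=0}^{m-1}D\Big(\frac im\eta,\frac{i+1}m\eta\Big). \]
By \eqref{cocycle} the sum is unchanged when $m$ is replaced by a multiple, so it is
independent of $m$. If $|\eta-\eta'|\leq\eps$, use the same $m$ for both points. The
quadrilateral with vertices $\frac im\eta$, $\frac{i+1}m\eta$, $\frac{i+1}m\eta'$,
$\frac im\eta'$ has diameter at most $2\eps$, so the sum of $D$ around it is zero.
Summing over $i$ gives $\Lambda_{\eta'}-\Lambda_\eta=D(\eta,\eta')$.

Now (a) follows from \eqref{rough} and \eqref{shift}, and (c) from \eqref{sharp} and
\eqref{shift}. For (b), let $v\in H^2_c(M)$ and
$u_\eta=G_\eta P_1v-v\in\cN_1(\eta,\eps)$. Then
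$D(\eta,\eta')P_1v=T_\eta u_\eta(y)-T_{\eta'}u_{\eta'}(y)$. Also $u_0=0$, by the
uniqueness in Proposition \ref{direct}. Hence
$\Lambda_\eta P_1v=-T_\eta u_\eta(y)$, and (b) follows from \eqref{rough}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{infinity}]
We first show that
\begin{equation}\label{fibre}
u\in\cS_1,\quad u|_Z=0\quad\Longrightarrow\quad Tu(y)=0 .
\end{equation}
For large $\rho$ let $f_\rho=P_1((1-\chi_\rho)u)$. Then $G_0f_\rho=(1-\chi_\rho)u$,
and $\Lambda f_\rho=0$ by Proposition \ref{localization}. The function $f_\rho$ is
supported in $\{\rho\leq r\leq\rho+1\}$, and $\|f_\rho\|\leq Ce^{\eps\rho/4}$. Let
$\theta_1,\dots,\theta_4$ be the vectors $(\pm1,0)$, $(0,\pm1)$. Using characteristic
functions, split $f_\rho=\sum_if_{\rho,i}$ with $\theta_i\cdot F\geq\rho/2$ on
$\supp f_{\rho,i}$. Then
\[ \|f_{\rho,i}\|_{m\eps\theta_i,0}\leq Ce^{-m\eps\rho/4},\qquad m\geq1 . \]
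It follows that
$|D(m\eps\theta_i,(m+1)\eps\theta_i)f_{\rho,i}|\leq Cm^2e^{-m\eps\rho/4}$, with $C$
independent of $m\geq1$ and $\rho$. Here we use \eqref{rough} for large $m$, and the
bounds on $G_\eta$ and $T_\eta$ at fixed $\eta$ for the finitely many other $m$.
Summing over $m$ and using \eqref{limit}, we obtain as $\rho\to\infty$
\[
0=\Lambda f_\rho=\sum_iD(0,\eps\theta_i)f_{\rho,i}+o(1)
=T\Big((1-\chi_\rho)u-\sum_iG_{\eps\theta_i}f_{\rho,i}\Big)(y)+o(1).
\]
By \eqref{shift}, $\|G_{\eps\theta_i}f_{\rho,i}\|_{0,2\eps}\leq Ce^{-\eps\rho/4}$. So
the argument of $T$ tends to $u$ in $\cN_1(0,2\eps)$, and \eqref{fibre} follows from
the continuity of $T$.

Next we remove the points of $Z$ other than $y$. Replace the coordinate $z$ by $-z$
in every end which does not contain $y$. This does not change $T$, and it gives
\eqref{fibre} for a new set $Z'$. In those ends the points of $Z'$ lie within a
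bounded distance of $-z(y)$, in the original coordinates. Hence $Z\cap Z'=\{y\}$
whenever $r(y)>R$, for a suitable $R$. Let $u\in\cS_1$ with $u(y)=0$. By Proposition
\ref{runge}(iii) there is $u'\in\cS_1$ which vanishes on $Z$ and equals $u$ on $Z'$.
Then $Tu(y)=Tu'(y)+T(u-u')(y)=0$.

Thus $Tu(y)=\Theta(y)u(y)$ for a matrix $\Theta(y)$ independent of $u$. Near any
point we can choose $n$ scattering solutions which form an invertible matrix $Y$.
There $\Theta=(TY)Y^{-1}$, so $\Theta\in W^{2,4}_{loc}$.
\end{proof}

\section{Gauge Equivalence and the Potential}\label{sec_gauge}

\begin{proposition}\label{everywhere}
There is a matrix function $\Theta\in W^{2,4}_{loc}(M)$ such that $Tu=\Theta u$ on
$M$ for all $u\in\cS_1$.
\end{proposition}

By Proposition \ref{infinity} the problem is now confined to a compact set, where
we may use harmonic weights of any growth. With $R$ as in that proposition, put
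$U=\Omega_{R+3}$ and $\Omega=\Omega_{R+5}$.

\begin{lemma}\label{Tcompact}
The map $T|_{\cS_1}$ extends to a linear map from solutions of $P_1u=0$ on $U$ to
solutions of $P_2u=0$ on $U$. For each compact set $K$ with
$\overline{\Omega}_{R+2}\subset K\subset U$ and all real harmonic $\varphi$ on $M$,
\[ \|e^{-\varphi}|Tu|_\varphi\|_{L^2(K)}\leq C_K\|e^{-\varphi}|u|_\varphi\|_{L^2(K)} . \]
\end{lemma}

\begin{proof}
For $u\in\cS_1$ write $Tu=\chi_{R+1}\Theta u+w$. Then $w=(1-\chi_{R+1})Tu$ is
supported in $\overline\Omega_{R+2}$ and solves $P_2w=-[P_2,\chi_{R+1}](\Theta u)$.
Since $\Theta$ is $C^1$, the estimate follows from \eqref{ce_compact}. Its case
$\varphi=0$ and Proposition \ref{runge}(ii) give the extension by continuity, and
the estimate passes to the limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{everywhere}]
Fix $y\in U$. A noncompact Riemann surface is a Stein manifold, and so admits a
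holomorphic embedding into $\C^3$ \cite[Theorem 5.3.9]{H}. Let $F:M\to\C^3=\R^6$ now
denote such an embedding, with $F(y)=0$. Then $Z=\{y\}$, and $\eta\cdot F$ is
harmonic for all $\eta\in\R^6$.

For $f\in L^2_c(\Omega)$ let $G_\eta f$ be the solution of $P_1u=f$ in $\Omega$ which
minimizes $\|e^{-\eta\cdot F}u\|_{L^2(\Omega)}$. It exists by \eqref{ce_compact} and
\eqref{duality}. The estimates \eqref{rough} and \eqref{sharp} hold in this setting,
with $T_\eta$ replaced by $T$, with $G_\eta f$ measured in
$e^{\eta\cdot F}L^2(\Omega)$, and with $u$ any solution on $U$, measured in
$e^{\eta\cdot F}L^2(U)$. Indeed, in the proof of Lemma \ref{uniform} one uses
\eqref{ce_compact} in place of \eqref{ce} to estimate $G_\eta$, while \eqref{Tlocal}
is supplied by Lemma \ref{Tcompact} and \eqref{cacc}. Define
\[ \Lambda_\eta f=T(\cR_1f-G_\eta f)(y). \]
Then $\Lambda_{\eta'}f-\Lambda_\eta f=T(G_\eta f-G_{\eta'}f)(y)$, and
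$\Lambda_\eta P_1v=T(v-G_\eta P_1v)(y)$ for $v\in H^2_c(\Omega)$. So the hypotheses
of Proposition \ref{localization} hold.

Suppose that $f$ vanishes on $U$. Then $\cR_1f$ and $G_\eta f$ are separately
solutions on $U$. If moreover $\theta\cdot F>0$ on $\supp f$, then
$TG_{t\theta}f(y)\to0$ by \eqref{rough}, and so $\Lambda f=T\cR_1f(y)$. By a partition
of unity, this formula holds for all $f\in L^2_c(\Omega)$ which vanish on $U$.

Let $u\in\cS_1$ with $u(y)=0$, and take $f=P_1(\beta u)$ with $\beta=1-\chi_{R+3}$.
Then $\cR_1f=\beta u$ equals $u$ on $U$, and Proposition \ref{localization} gives
$Tu(y)=\Lambda f=0$. We conclude as in the last paragraph of the proof of
Proposition \ref{infinity}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The operator $P_2\Theta-\Theta P_1$ has order at most one and coefficients in
$L^4_{loc}$, and it annihilates $\cS_1$. By Proposition \ref{runge}(iii) and
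continuity, each point has a neighbourhood on which the $1$-jets of $3n$ scattering
solutions form a basis. Hence $P_2\Theta=\Theta P_1$. The first order part of this
identity is
\begin{equation}\label{parallel}
d\Theta=i(\Theta X_1-X_2\Theta).
\end{equation}
As $X_1$ and $X_2$ are Hermitian, \eqref{parallel} shows that the Hilbert--Schmidt
norm of $\Theta$ is constant. It follows that $|d\Theta|\leq Ce^{-\gamma r}$.
Integrating along rays and circles, we find constant matrices $\Theta_k$ with
$\Theta=\Theta_k+O(e^{-\gamma r})$ on $E_k$. Since $(\Theta-I)u\in L^2$ for all
$u\in\cS_1$, and the datum $f_-$ of $u$ is arbitrary, we have $\Theta_k=I$. Thus
$\Theta\in I+e^{-\gamma r}W^{1,\infty}$.

By \eqref{parallel}, the matrix $Y=\Theta^*\Theta-I$ satisfies $dY=i[Y,X_1]$. So its
norm is constant, and it tends to zero at infinity. Hence $\Theta$ is unitary.
Equation \eqref{parallel} is the required relation between $X_1$ and $X_2$. It says
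that $(d+iX_2)\Theta=\Theta(d+iX_1)$, and since $\Theta$ is unitary,
\[ (d+iX_2)^*(d+iX_2)\Theta=\Theta(d+iX_1)^*(d+iX_1). \]
Subtracting this from $P_2\Theta=\Theta P_1$ leaves $V_2\Theta=\Theta V_1$. Together
with the reduction at the end of Section \ref{sec_cgo}, this proves the theorem.
\end{proof}

\end{document}
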